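# COHEN–LENSTRA LIMITS FOR THE TORSION OF RANDOM TWO-DIMENSIONAL SPANNING TREES VIA TRANSFER-IMPEDANCES

Claude

*Autonomous unpublished manuscript*

Running Head: TORSION OF RANDOM HYPERTREES

**ABSTRACT:** Let $\mathbf T$ be a random two-dimensional spanning tree on $n$ vertices, chosen with Kalai's weights $|H_1(\mathbf T)|^2$. Kahle and Newman conjectured that the Sylow $p$-subgroup of $H_1(\mathbf T)$ converges in law to the Cohen–Lenstra distribution, and Mészáros showed that this fails for $p=2$. We prove the conjecture for every odd prime, with asymptotic independence between different primes. For every prime, including $2$, we show that $\dim H_1(\mathbf T;\mathbb F_p)$ has bounded exponential moments of all orders. The earlier upper bound on this dimension was $o(n^2)$. The proofs count cocycles, using a transfer-impedance determinant for the probability that a given cochain is a cocycle.

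## 1 Introduction

This paper concerns torsion in the two-dimensional analogue of a uniform spanning tree. Put $N=\binom{n-1}{2}$. A *hypertree* on $[n]=\{1,\dots,n\}$ is a simplicial complex with all $\binom n2$ edges and with $N$ triangles whose boundaries are linearly independent over $\mathbb R$. We identify a hypertree with its set of triangles. Its first integer homology group is finite, and Kalai [Ka] proved that
$$\mathbf P(\mathbf T=S)=|H_1(S)|^2\,n^{-\binom{n-2}{2}}$$
defines a probability measure on hypertrees $S$. The random complex $\mathbf T=\mathbf T_n$ is called the *determinantal hypertree*.

The group $H_1(\mathbf T)$ is very large: the logarithm of its order grows like $n^2$ [KN, Me5]. Nevertheless, its part at a fixed prime $p$ has been expected to stay bounded. The *Cohen–Lenstra distribution* [CL] gives a finite abelian $p$-group $\Gamma$ probability proportional to $1/|\mathrm{Aut}\,\Gamma|$. Experiments led Kahle, Lutz, Newman and Parsons [KLNP] to predict this law for uniformly chosen hypertrees, and Kahle and Newman [KN] conjectured it for $\mathbf T$.

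Mészáros [Me2] disproved the conjecture for $p=2$ by finding cocycles supported on short odd cycles. He proved a Cohen–Lenstra law for a simpler determinantal matrix model [Me1]. For $\mathbf T$ itself, the strongest result we know of is that $\dim H_1(\mathbf T;\mathbb F_p)=o(n^2)$ in probability [Me3, Me4]. See [MP] for recent related work on these measures.

Our first aim is to prove the conjecture at all odd primes. Our second is to replace $o(n^2)$ by $O(1)$ at all primes. Write $\mathrm{Sur}(\Gamma,G)$ for the set of surjective homomorphisms from $\Gamma$ to $G$. For a set $\mathcal P$ of primes, write $\Gamma_{\mathcal P}$ for the product of the corresponding Sylow subgroups.

**Theorem 1.1**

*(a) For every finite abelian group $G$ of odd order, $\mathbf E|\mathrm{Sur}(H_1(\mathbf T_n),G)|\to1$. If $\mathcal P$ is a finite set of odd primes and $\Gamma=\Gamma_{\mathcal P}$ is a finite abelian group, then*
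$$\mathbf P\big(H_1(\mathbf T_n)_{\mathcal P}\cong\Gamma\big)\longrightarrow\frac1{|\mathrm{Aut}\,\Gamma|}\prod_{p\in\mathcal P}\prod_{i\ge1}(1-p^{-i}).$$

*(b) For every prime $p$ and every $r\geq 1$,*
$$\sup_n\mathbf E\,p^{\,r\dim H_1(\mathbf T_n;\mathbb F_p)}<\infty .$$

For example, $\mathbf T_n$ has no $3$-torsion with probability tending to $0.5601\ldots$. We do not identify the limit law at $2$, and we do not treat uniformly chosen hypertrees.

The starting point is the theorem of Burton and Pemantle [BP] that the probabilities of containing or avoiding given edges in a uniform spanning tree are determinants built from the transfer-impedance matrix. Lyons [Ly] extended this to complexes. A cochain is a cocycle of $\mathbf T$ exactly when $\mathbf T$ avoids a certain set of triangles, so the expected number of cocycles is a sum of such determinants.

Passing from these expectations to a limit law is the moment method of Wood [Wo]. Estimating the sum by Hadamard's inequality and large deviations is the approach of [Me3, Me4], and Lemma 3.4 is a stability version of that estimate. Hadamard's inequality loses a factor exponential in $n$, so it cannot give the limit. We therefore keep the determinant in the two ranges that matter. For cochains that look random, we truncate its expansion in principal minors. For cochains of small support, we expand it as a sum over forests.

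Section 2 sets up notation and the determinant formulas. Section 3 counts cocycles that are far from coboundaries, and Section 4 counts those with small support. Section 5 combines the two counts to prove Theorem 1.1. Two auxiliary estimates of a more standard kind are proved in the appendix.

## 2 Notation and a Transfer-Impedance Formula

Orient the edges and triangles on $[n]$ arbitrarily. Let $\partial$ be the boundary matrix from triangles to edges and $\partial_1$ the one from edges to vertices. For a set $Y$ of triangles put
$$L_Y=\sum_{\sigma\in Y}(\partial\sigma)(\partial\sigma)^T .$$
Let $L=\partial\partial^T$ and $L'=\partial_1^T\partial_1$. A direct computation gives $L+L'=nI$ and $LL'=0$. Thus $\Pi=L/n$ is the orthogonal projection onto the $N$-dimensional cycle space, and $L'/n$ is the transfer-impedance matrix of the complete graph. The corresponding matrix for triangles is $K=\partial^T\partial/n$, whose diagonal entries are $3/n$.

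We write $M[S]$ for the principal submatrix of $M$ indexed by $S$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The following lemma is known [BP, Ka, Ly].

**Lemma 2.1** *For any numbers $w_\sigma$,*
$$\mathbf E\prod_{\sigma\in\mathbf T}(1+w_\sigma)=\det\Big(I+\frac1n\sum_\sigma w_\sigma(\partial\sigma)(\partial\sigma)^T\Big).\tag{1}$$
*For any sets $S$ and $Y$ of triangles,*
$$\mathbf P(S\subseteq\mathbf T)=\det K[S]\le(3/n)^{|S|},\qquad \mathbf P(\mathbf T\subseteq Y)=\det M_Y,\tag{2}$$
*where $M_Y=I-L_{Y^c}/n=(L_Y+L')/n$.*

Proof: The lattice of integer cycles has Gram determinant $n^{n-2}$, the number of spanning trees of the complete graph. The boundaries of the triangles of a hypertree $S$ span a sublattice of index $|H_1(S)|$. Hence $\det K[S]=\mathbf P(\mathbf T=S)$ whenever $|S|=N$. The Cauchy–Binet formula on the cycle space now gives (1).

The right side of (1) equals $\det(I+\mathrm{diag}(w)K)$. Comparing coefficients and using Hadamard's inequality gives the first part of (2). For the second part take $w=-\mathbf 1_{Y^c}$. $\Box$

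Fix a finite abelian group $G$ of order $g\ge2$. Constants may depend on $G$. A *cochain* is a function $f:[n]^2\to G$ with $f(x,x)=0$ and $f(y,x)=-f(x,y)$. Its *support* is the graph of edges on which it is nonzero. Put
$$\delta f(x,y,z)=f(x,y)+f(y,z)+f(z,x),$$
and let $Y_f$ be the set of triangles on which $\delta f$ vanishes.

Two cochains lie in the same *class* if they differ by a coboundary $\phi(y)-\phi(x)$. There are $g^N$ classes, all of the same size. The group $H^1(\mathbf T;G)=\mathrm{Hom}(H_1(\mathbf T),G)$ consists of the classes with $\mathbf T\subseteq Y_f$. Such a class is surjective if and only if the class of $\chi\circ f$ is nonzero for every character $\chi\ne1$ of $G$.

The *weight* of a class is the least size of the support of a representative. Its *density* is
$$\beta(f)=n^{-3}\,\#\{(x,y,z):\delta f(x,y,z)\ne0\}.$$
For each $z$, the cochain $\delta f(\cdot,\cdot,z)$ is in the class of $f$. Averaging over $z$, as in [MW], gives
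$$\text{weight of }f\ \le\ \beta(f)\,n^2/2.\tag{3}$$
Call $f$ *$\epsilon$-spread* if $\beta(\chi\circ f)\ge\epsilon$ for every $\chi\neq1$.

Finally, let $q_{xy}$ be the law of $f(x,z)+f(z,y)$ when $z$ is uniform on $[n]$. For $e=\{x,y\}$ we have
$$M_{Y_f}(e,e)=q_{xy}(f(x,y)).\tag{4}$$

## 3 Cocycles Far from Coboundaries

**Theorem 3.1** *For every $G$ and every $0<\epsilon\le1/4$, the expected number of $\epsilon$-spread classes in $H^1(\mathbf T;G)$ tends to $1$.*

For a character $\chi$, let $A_\chi$ be the Hermitian $n\times n$ matrix with entries $\chi(f(x,y))/n$. Then $\|A_\chi\|_F=1$, and the spectrum of $A_\chi$ depends only on the class of $f$. Also
$$\sum_u q_{xy}(u)\chi(u)=nA_\chi^2(x,y).\tag{5}$$
Since $\mathrm{tr}\,A_\chi^3$ is the average of $\chi(\delta f)$ over all triples,
$$1-2\beta(\chi\circ f)\ \le\ \mathrm{tr}\,A_\chi^3\ \le\ 1-\big(1-\cos(2\pi/g)\big)\beta(\chi\circ f).\tag{6}$$
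Call $f$ *$\eta$-flat* if $\mathrm{tr}\,|A_\chi|^3\le\eta$ for every $\chi\ne1$.

The plan is as follows. For a cocycle of $\mathbf T$, each $A_\chi$ is nearly idempotent, and this forces a spread cocycle to be flat. For flat $f$, only the low-order minors of $K$ matter in (1). After averaging over $f$, those minors count small subcomplexes of $\mathbf T$ without free edges, which are unlikely to exist.

A *core* is a nonempty set of triangles in which no edge belongs to exactly one triangle. The next two lemmas are proved in the appendix.

**Lemma 3.2** *Let $f$ have independent values on the edges, with arbitrary laws. Fix $r\geq1$ and $s>0$. There is $C=C(r,s)$ such that, with probability at least $1-\exp(Cn-s^2n^2/16)$,*
$$\mathrm{tr}\big((A_\chi-\mathbf EA_\chi)B\big)\le s$$
*for all Hermitian $B$ of rank at most $r$ with $\|B\|_F\le1$.*

**Lemma 3.3** *For every $a\geq 1$ there is $\zeta>0$ such that $\sum_S(a/n)^{|S|}\to0$. The sum is over cores $S$ on $[n]$ that have at most $\zeta n^2$ triangles and contain no boundary of a tetrahedron.*

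The sampling argument in the next proof is a simple instance of the low-complexity method for nonlinear large deviations [CD].

**Lemma 3.4** *Fix $\kappa>0$. The sum of $\mathbf P(\mathbf T\subseteq Y_f)$, over all $f$ with $\|A_\chi-A_\chi^2\|>\kappa$ for some $\chi$, tends to $0$.*

Proof: Fix a small $\alpha>0$ and put $k=\lceil\alpha^{-4}\rceil$. Given $f$ and vertices $z_1,\dots,z_k$, let $\tilde q_{xy}$ be the empirical law of the $k$ values $f(x,z_i)+f(z_i,y)$. If the $z_i$ are independent and uniform, then $\mathbf E\|\tilde q_{xy}-q_{xy}\|_2^2\le1/k$. For each $f$ we may therefore fix the $z_i$ so that
$$\sum_{x,y}\|\tilde q_{xy}-q_{xy}\|_2^2\le\alpha^4n^2.$$

Set $\pi_{xy}=(\tilde q_{xy}+\alpha)/(1+g\alpha)$, a probability law on $G$. As $f$ varies, the array $\pi$ takes at most $n^kg^{kn}=e^{o(n^2)}$ values. For every $u\in G$,
$$q_{xy}(u)\le(1+g\alpha)\,\pi_{xy}(u)\,\big(1+\|\tilde q_{xy}-q_{xy}\|_2/\alpha\big).$$
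Hadamard's inequality, (2), (4) and Cauchy–Schwarz give
$$\mathbf P(\mathbf T\subseteq Y_f)\le\prod_{x<y}q_{xy}(f(x,y))\le e^{(g+1)\alpha n^2}\prod_{x<y}\pi_{xy}(f(x,y)).\tag{7}$$

Let $\bar A_\chi$ be the mean of $A_\chi$ under the product law $\prod_{x<y}\pi_{xy}$. We have $\|\pi_{xy}-q_{xy}\|_1\le\sqrt g\,\|\tilde q_{xy}-q_{xy}\|_2+2g\alpha$. By (5), it follows that $\|\bar A_\chi-A_\chi^2\|_F\le3g\alpha$. If $3g\alpha\le\kappa/2$, every $f$ in our sum thus satisfies $\|A_\chi-\bar A_\chi\|>\kappa/2$ for some $\chi$.

For a fixed array $\pi$, Lemma 3.2 with $r=1$ bounds the product measure of such $f$ by $g\exp(Cn-\kappa^2n^2/64)$. Choose $\alpha$ so that also $(g+1)\alpha<\kappa^2/128$. Summing (7) over $f$ and $\pi$ proves the lemma. $\Box$

**Lemma 3.5** *If $\eta>0$ is small enough in terms of $g$, the expected number of $\eta$-flat classes in $H^1(\mathbf T;G)$ tends to $1$.*

Proof: Let $\mathbf E_f$ denote averaging over a uniform cochain, and put
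$$X_\sigma=g\mathbf 1_{\{\sigma\in Y_f\}}-1=\sum_{\chi\ne1}\chi(\delta f(\sigma)),\qquad \Delta=\frac1n\sum_\sigma X_\sigma(\partial\sigma)(\partial\sigma)^T.$$
By (1), $\det(I+\Delta)=g^N\mathbf P(\mathbf T\subseteq Y_f)$. The expectation in the lemma is therefore $\mathbf E_f[\det(I+\Delta)\mathbf 1_{\rm flat}]$. Again by (1),
$$\det(I+z\Delta)=\sum_k c_kz^k,\qquad c_k=\sum_{|S|=k}\mathbf P(S\subseteq\mathbf T)\prod_{\sigma\in S}X_\sigma .$$
Put $k_*=\lfloor16g^2\eta n^2\rfloor$ and $D=\sum_{k\le k_*}c_k$. It suffices to prove three statements:

(i) $\det(I+\Delta)-D\to0$, uniformly over flat $f$;

(ii) $\mathbf E_f[\,|D|\,\mathbf 1_{\rm not\ flat}]\to0$;

(iii) $\mathbf E_fD\to1$.

For (i), Fourier inversion in (5) shows that for $e=\{x,y\}$,
$$\Delta(e,e)=\sum_{\chi\ne1}n^2A_\chi^2(x,y)A_\chi(y,x)-\frac{2(g-1)}n .$$
Hence $\mathrm{tr}\,\Delta=\frac{n^2}2\sum_{\chi\ne1}\mathrm{tr}\,A_\chi^3+O(n)$. The squares of the diagonal entries sum to at most $gn^2\sum_{\chi\ne1}\mathrm{tr}\,A_\chi^4+O(1)$. Two distinct edges lie in at most one common triangle, so the squares of the other entries sum to at most $g^2n$.

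For flat $f$ and large $n$, both $|\mathrm{tr}\,\Delta|$ and $\|\Delta\|_F^2$ are therefore at most $2g^2\eta n^2$. Apply $|1+w|\le\exp(\mathrm{Re}\,w+|w|^2/2)$ to the eigenvalues of $z\Delta$. On $|z|=2$ this gives $|\det(I+z\Delta)|\le e^{8g^2\eta n^2}$. By Cauchy's estimate,
$$\sum_{k>k_*}|c_k|\le2^{-k_*}e^{8g^2\eta n^2}\to0 .$$

For (ii), note that $|c_k|\le\binom Nkg^k$ for every $f$. Thus $|D|\le\exp(C\eta\log(1/\eta)\,n^2)$, with $C$ depending only on $g$.

Suppose that $\mathrm{tr}\,|A_\chi|^3>\eta$. The eigenvalues of modulus at most $\eta/2$ contribute at most $\eta/2$, and there are at most $4/\eta^2$ others. Let $B$ be the part of $A_\chi$ belonging to those others, scaled to have Frobenius norm $1$. Then $\mathrm{tr}(A_\chi B)>(\eta/2)^{1/3}$.

For uniform $f$ and $\chi\ne1$, the mean of $A_\chi$ is $I/n$, whose Frobenius norm is $n^{-1/2}$. Lemma 3.2 with $s=\frac12(\eta/2)^{1/3}$ shows that, for large $n$, the cochain $f$ fails to be flat with probability at most $\exp(-\eta^{2/3}n^2/110)$. For small $\eta$ this proves (ii).

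For (iii), expand $\prod_{\sigma\in S}X_\sigma$ as a sum of fewer than $g^{|S|}$ characters of the group of cochains, where $S\neq\emptyset$. Each has mean $0$ or $1$. All have mean $0$ if some edge lies in exactly one triangle of $S$. Also $\mathbf P(S\subseteq\mathbf T)=0$ if $S$ contains the boundary of a tetrahedron. Since $c_0=1$, the bound in (2) gives
$$0\le\mathbf E_fD-1\le\sum_S(3g/n)^{|S|},$$
summed over cores with at most $k_*$ triangles and no tetrahedron boundary. Lemma 3.3 applies once $16g^2\eta\le\zeta$. $\Box$

Proof of Theorem 3.1: Fix $\eta\le1/2$ as in Lemma 3.5. By (6), every $\eta$-flat class is $\epsilon$-spread. Choose $0<\kappa\le\eta/2$ with $8\kappa<(1-\cos(2\pi/g))\epsilon$.

Suppose that $f$ is $\epsilon$-spread, $\chi\neq1$, and $\|A_\chi-A_\chi^2\|\le\kappa$. Each eigenvalue $\lambda$ of $A_\chi$ satisfies $|\lambda|\le2\kappa$ or $\lambda\ge1-2\kappa$. If the second case occurs, then
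$$\mathrm{tr}\,A_\chi^3\ge(1-2\kappa)^3-2\kappa\ge1-8\kappa,$$
contrary to (6). So $\|A_\chi\|\le2\kappa$, and $\mathrm{tr}\,|A_\chi|^3\le\eta$.

Every spread class that is not flat is therefore counted in Lemma 3.4. Lemma 3.5 completes the proof. $\Box$

## 4 Cocycles of Small Support

**Theorem 4.1** *For every $G$ there are $\epsilon>0$ and $C$ with the following property. For all $n$ and $1\le m\le\epsilon n^2$, the expected number of classes of weight $m$ in $H^1(\mathbf T;G)$ is at most $Ce^{-m/5}$. If $g$ is odd, this expectation also tends to $0$ for each fixed $m$.*

The exponential decay comes from a comparison of two constants. Each edge of the support forbids about $n$ triangles, which costs a factor of about $e^{-2}$. The determinant organizes the support into trees in which an edge has about $2n$ possible children, each of weight $1/n$. Such trees have growth rate $2e$, and $2e\cdot e^{-2}<1$. Most of the work goes into controlling the roots of the trees and the vertices of large degree.

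The first lemma removes $L'$ from the part of the determinant indexed by the support. Left in place, that term would cost a factor exponential in $n$.

**Lemma 4.2** *Let $F$ be a graph on $[n]$ with $m$ edges and maximum degree at most $n/4$. For every set $Y$ of triangles,*
$$\mathbf P(\mathbf T\subseteq Y)\le e^{8m/n}\det\big(L_Y[F]/n\big)\prod_{e\notin F}M_Y(e,e).$$

Proof: Let $R$ be the matrix whose column $e$ is $\Pi\mathbf 1_e$ for $e\in F$ and $\mathbf 1_e$ otherwise. Then $\det R=\det(I-L'[F]/n)$. (By [BP], this is the probability that a uniform spanning tree of the complete graph avoids $F$.) The eigenvalues of $L'[F]$ lie in $[0,n/2]$ and sum to $2m$, so $\det R\ge e^{-4m/n}$.

Since $\Pi M_Y\Pi=L_Y/n$, the $F$-block of $R^TM_YR$ is $L_Y[F]/n$. The remaining diagonal entries are those of $M_Y$. Apply Fischer's inequality to $R^TM_YR$ and use (2). $\Box$

Now let $f$ have support $F$ with $m$ edges, and fix $0<\theta\le1/4$. Call a vertex *heavy* if its degree in $F$ exceeds $\theta n$, and *light* otherwise. An edge or triangle is light if all its vertices are. Let $h\le2m/(\theta n)$ be the number of heavy vertices. Let $F_0$ be the set of light edges of $F$, and put $m_0=|F_0|$.

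For an oriented light edge $e=(b,c)$ and $u\ne0$, define
$$J_e(u)=\frac1n\#\{a\text{ heavy}:f(b,a)+f(a,c)=u\},\qquad J_e=\sum_{u\ne0}J_e(u),\qquad J=\sum_{e\text{ light}}J_e .$$
These quantities depend only on the values of $f$ on edges that meet the heavy set. Finally put
$$t=2/5,\qquad y=te^{-2t}.$$

**Lemma 4.3** *For every $\gamma>0$ there is $C$ such that the following holds for all sufficiently small $\theta$, uniformly in $n$ and $m$. Fix the heavy set and the values of $f$ on the edges meeting it. Then*
$$\sum_f y^{m_0}\det\big(L_{Y_f}[F_0]/n\big)\le C\exp(tJ+\gamma m),$$
*where the sum is over all cochains with these data and with support of size $m$.*

Proof: We expand the determinant into diagrams, simplify their roots, and then sum.

*The expansion.* A triangle of $Y_f$ containing an edge of $F_0$ is of one of three kinds.

1. It has a heavy vertex. Together these triangles contribute the diagonal matrix with entries $nJ_e(f(e))$ to $L_{Y_f}[F_0]$.
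2. It is light and has exactly two edges $zx,zx'$ in $F_0$. Then $f(z,x)=f(z,x')$, and we call the two edges *linked*. Together these triangles contribute a signed Laplacian $L_2$ of the graph of links on the node set $F_0$.
3. It is light and has all three edges in $F_0$. We call it *full*. In the positive semidefinite order, its contribution is at most $3$ times the diagonal indicator matrix of its edges.

Thus $L_{Y_f}[F_0]\preceq L_2+Q$, where $Q$ is diagonal and $Q(e,e)$ is $nJ_e(f(e))$ plus three times the number of full triangles containing $e$.

By Cauchy–Binet, as in the matrix-tree theorem for signed graphs [Za], $\det(L_2+Q)$ is a sum over spanning subgraphs of the graph of links. Each component is either a rooted tree, with factor $Q(e,e)$ at its root $e$, or unicyclic, with factor $0$ or $4$. The factor is $0$ if all edges on the cycle contain a common vertex of $[n]$. To see this, orient them away from that vertex; every link on the cycle then has the form $\mathbf 1_e-\mathbf 1_{e'}$.

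Give each cycle both of its directions, with factor $2$ for each. Then $\det(L_{Y_f}[F_0]/n)$ is at most the total weight of the following *diagrams*. Each $e\in F_0$ takes one of three roles:

- it points to a linked edge, its *parent*, with weight $1/n$;
- it is a *heavy root*, with weight $J_e(f(e))$;
- it is a *full root* and chooses a full triangle containing it, with weight $3/n$.

Each directed cycle of pointers carries an extra factor $2$, and the edges on such a cycle have no common vertex.

*The roots.* Among the triangles chosen by full roots, select a maximal edge-disjoint family by a fixed rule. Call these the *seeds*. In each seed, mark one root that chose it.

Erase the roles of the two unmarked edges of each seed. Write $w_v$ for the degree of $v$ in $F$. The total weight of all possible roles of an edge $ac\in F_0$ is at most $3(w_a+w_c)/n$, even allowing the factor $2$ for a cycle through it. Indeed, each vertex $z$ with $\{a,c,z\}\in Y_f$ contributes at most $3/n$, and every such $z$ is a neighbor of $a$ or $c$ in $F$. We assign this larger weight to each unmarked seed edge.

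By maximality, any full root outside the seeds has chosen a triangle containing a seed edge. Record the root as a *stepchild* of one such seed edge. The two edges determine the chosen triangle, so no information is lost.

What remains is a collection of heavy roots, intact cycles and seeds, with stepchildren attached to seed edges and trees of descendants attached to all of these edges. This collection, with the value recorded on each edge, determines $f$.

*The summation.* Include a factor $y$ for each edge. We drop all requirements that different parts of the collection use different edges.

An edge with a given value has at most $2n$ possible children, and the value of each child is forced. Since $ye^{2t}=t$, induction on height shows that the total weight of all trees of descendants, including the factor $y$ of the top edge, is at most $t$. The heavy roots and their descendants therefore contribute at most
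$$\prod_{e,u}\big(1+tJ_e(u)\big)\le e^{tJ}.$$

For a cycle of $k$ edges, consider the $k$ vertices shared by consecutive edges. They are not all equal. There are at most $2^k$ choices for the positions at which this vertex changes. If there are $s\geq1$ changes, the cycle is determined by $s$ shared vertices and one further vertex for each of the other $k-s$ edges. So there are at most $(2n)^k$ cycles, each with at most $g$ assignments of values. Cycles and their descendants contribute at most
$$\exp\Big(\sum_{k\ge1}2g(2t)^k\Big)=e^{8g}.$$

A seed edge has at most $2ng$ possible stepchildren with values. With its stepchildren and all descendants, it contributes at most $te^{6gt}$. Thus a seed $abc$ with marked edge $ab$, summed over its values, has weight at most
$$C_1n^{-3}(w_a+w_c)(w_b+w_c)\le2C_1n^{-3}(w_a^2+w_b^2+w_c^2),$$
where $C_1$ depends only on $g$.

The degrees $w_v$ depend on all of $f$, so we record them as labels on the vertices of the seeds. The labels are at most $\theta n$, and their sum over distinct vertices is at most $2m$. Fix $\lambda<1$ with $\lambda^{-2}\le e^{\gamma/2}$. At the cost of a factor $e^{\gamma m/2}$, we may insert a factor $\lambda^{w_v}$ for each distinct labelled vertex.

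List the $j$ seeds in any of their $j!$ orders, and sum over them one at a time. Each vertex of the next seed is either already labelled or receives a new label. The total weight of these options is at most
$$n+n\sum_{w\ge1}\lambda^w\le C_\lambda n .$$
With an additional factor $w_v^2$, it is at most
$$2\theta mn+n\sum_{w\geq 1} w^2\lambda^w\le C_\lambda n(1+\theta m).$$
Each seed therefore contributes at most $C_2(1+\theta m)$, where $C_2$ depends only on $g$ and $\lambda$. Dividing by $j!$ and summing over $j$ bounds the contribution of all seeds by
$$\exp\big(\gamma m/2+C_2(1+\theta m)\big).$$
Take $\theta\le\gamma/(2C_2)$ and multiply the three contributions. $\Box$

Proof of Theorem 4.1: We sum $\mathbf P(\mathbf T\subseteq Y_f)$ over cochains $f$ whose support has size $m$ and is smallest in their class. Write $o_*$ for any quantity that can be made arbitrarily small, uniformly for $1\le m\le\epsilon n^2$, by choosing first $\theta$ small, then $\epsilon$ small, and then $n$ large. In particular $h/n\le2\epsilon/\theta=o_*$ and $h^2\le4\epsilon m/\theta^2=o_*m$.

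For a heavy vertex $a$, let $\rho_a$ be the law of $f(a,z)$ for uniform $z\in[n]$. By minimality, $\rho_a$ is largest at $0$; otherwise a coboundary at $a$ would shrink the support. So the number of pairs $\{b,c\}$ with $f(a,b)\ne f(a,c)$ is
$$\frac{n^2}2\Big(1-\sum_u\rho_a(u)^2\Big)\ge\frac{n^2}{2}\big(1-\rho_a(0)\big)=\frac{n\deg a}2 .$$
At most $hn$ of these pairs meet the heavy set. Summing over $a$ gives
$$J\ge(m-m_0)/2-h^2.\tag{8}$$

Apply Lemma 4.2 to $F_0$, and write $M=M_{Y_f}$. We bound $M(e,e)$ for the three kinds of edges outside $F_0$.

If both ends of $e$ are heavy, we use $M(e,e)\le1$.

If $e=ab$ with $a$ heavy and $b$ light, then (4) gives
$$M(e,e)\le\rho_a(f(a,b))+\frac{\deg b}n\le\big(\rho_a(f(a,b))+\sqrt\epsilon\big)\exp\Big(\frac{\deg b}{n\sqrt\epsilon}\Big).$$
The exponential factors multiply to at most $\exp(4\sqrt\epsilon\,m/\theta)=e^{o_*m}$.

If $e$ is light and outside $F_0$, then $M(e,e)\le\exp(-J_e-s_e/n)$. Here $s_e$ counts the light triangles containing $e$ that have exactly one edge in $F_0$. Each edge of $F_0$ lies in at least $n-h-2\theta n$ such triangles, and each such triangle has two edges outside $F_0$. Also $\sum_{e\in F_0}J_e\le mh/n$. The product of these diagonal entries is therefore at most $\exp(-J-2m_0+o_*m)$.

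Together these estimates give
$$\mathbf P(\mathbf T\subseteq Y_f)\le e^{-J-2m_0+o_*m}\det\big(L_{Y_f}[F_0]/n\big)\prod_{a\text{ heavy},\ b\text{ light}}\big(\rho_a(f(a,b))+\sqrt\epsilon\big).$$

First sum over the values on light edges. This leaves $J$, $m_0$ and the $\rho_a$ fixed. Since $e^{-2}/y=\frac52e^{-6/5}<e^{-0.28}$, Lemma 4.3 and (8) bound the result by
$$Ce^{-0.6J-0.28m_0+(\gamma+o_*)m}\prod_{a,b}\big(\rho_a(f(a,b))+\sqrt\epsilon\big)\le Ce^{(-0.28+\gamma+o_*)m}\prod_{a,b}\big(\rho_a(f(a,b))+\sqrt\epsilon\big).$$

Three sums remain.

- For a given heavy set and given $\rho_a$, summing the product over the values $f(a,b)$ gives at most $(1+g\sqrt\epsilon)^{hn}=e^{o_*m}$.
- The values on edges between heavy vertices can be chosen in at most $g^{h^2}=e^{o_*m}$ ways.
- The heavy set and its laws $\rho_a$ can be chosen in at most $(n+1)^{(g+1)\cdot2m/(\theta n)}=e^{o_*m}$ ways.

Taking $\gamma=0.04$ and the total error $o_*$ below $0.04$ gives the bound $Ce^{-m/5}$ for large $n$. Increasing $C$ covers the remaining $n$.

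Now let $g$ be odd and $m$ fixed. For large $n$ every vertex is light, and the entries of $L_{Y_f}[F]$ are bounded in terms of $m$. Lemma 4.2 gives $\mathbf P(\mathbf T\subseteq Y_f)=O(n^{-m})$, with probability zero when $L_{Y_f}[F]$ is singular. We claim that the matrix is singular unless every component of $F$ has more edges than vertices. Only $O(n^{m-1})$ cochains satisfy this condition, so the claim finishes the proof.

Choose one element from each pair $\{u,-u\}$ of nonzero elements of $G$, and orient each edge of $F$ so that $f$ takes the chosen value. This is possible because $g$ is odd. Linked edges now both point toward their common vertex or both point away from it. Hence $L_2$ is the ordinary Laplacian of the graph of links, and its nullity is the number of components of that graph.

The matrix $L_{Y_f}[F]$ is block diagonal over the components of $F$. Consider a component with no more edges than vertices. It contains at most one triangle. If it has no full triangle, its block is a block of $L_2$ and is singular.

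Suppose that it has a full triangle. At each corner $z$, the two edges of the triangle have different values $f(z,\cdot)$, since the third edge has nonzero value. Split every vertex $z$ of the component into copies, one for each value of $f(z,\cdot)$ on its incident edges. This adds at least three vertices and no edges, so the resulting graph has at least three components. Linked edges remain adjacent after the splitting. Thus this block of $L_2$ has nullity at least three. The full triangle adds a matrix of rank one, so the block is again singular. $\Box$

**Remark:** Oddness was used only to choose the orientation in the last part of the proof. For $G=\mathbb F_2$, a support that is an odd cycle of length at least five gives a nonsingular block. These are the cocycles behind the counterexample in [Me2].

## 5 Moments and the Limit Law

A cocycle can be far from coboundaries while its image under some character is close to one. Neither Theorem 3.1 nor Theorem 4.1 counts such a cocycle. We handle these by proving part (b) first.

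Proof of Theorem 1.1 (b): We may take $r$ to be an integer. Put $V=H^1(\mathbf T;\mathbb F_p)$, which has the same dimension as $H_1(\mathbf T;\mathbb F_p)$. For a small $\epsilon>0$ let
$$S=\{v\in V:\beta(v)\le\epsilon\}.$$
A $2r$-tuple of elements of $S$ is a class in $H^1(\mathbf T;\mathbb F_p^{2r})$ of density at most $2r\epsilon$. By (3) and Theorem 4.1, $\mathbf E|S|^{2r}$ is bounded if $\epsilon$ is small enough.

Let $U$ be a subspace of $V$ that is maximal subject to $U\cap S=\{0\}$. The set $S$ is closed under scalar multiplication, so maximality gives $V=U+S$. Hence $|V|\le|U||S|$.

Every linearly independent $2r$-tuple in $U$ is an $\epsilon$-spread class in $H^1(\mathbf T;\mathbb F_p^{2r})$. If $\dim U\ge2r$, there are at least $|U|^{2r}/4$ such tuples. Otherwise $|U|\le p^{2r}$. Theorem 3.1 therefore shows that $\mathbf E|U|^{2r}$ is bounded. By Cauchy–Schwarz, so is $\mathbf E|V|^r$. $\Box$

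We use the following consequence of [Wo, Theorem 3.1 and Lemma 3.2]. Let $\mathcal P$ be a finite set of primes and let $\Gamma_n$ be random finite abelian groups. Suppose that $\mathbf E|\mathrm{Sur}(\Gamma_n,G)|\to1$ for every finite abelian $G$ with $G=G_{\mathcal P}$. Then $(\Gamma_n)_{\mathcal P}$ converges in law to the product of independent Cohen–Lenstra $p$-groups, $p\in\mathcal P$.

Proof of Theorem 1.1 (a): Let $g>1$ be odd. Put $X=|\mathrm{Sur}(H_1(\mathbf T),G)|$, and let $X'$ be the number of $\epsilon$-spread classes in $H^1(\mathbf T;G)$. Spread classes are surjective, so $X'\le X$. By Theorem 3.1, $\mathbf EX'\to1$.

Suppose that $X\ne X'$. Then for some surjective $f$ and some $\chi\neq 1$, the class $\chi\circ f$ is nonzero and has density less than $\epsilon$. Its values are $g$th roots of unity. By (3), $H^1(\mathbf T;\mathbb Z/g)$ then contains a class of weight between $1$ and $\epsilon n^2/2$. For small $\epsilon$, both assertions of Theorem 4.1 and dominated convergence show that $\mathbf P(X\ne X')\to0$.

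By left exactness of $\mathrm{Hom}$, the order of $H^1(\mathbf T;G)$ is at most the product of the orders of $H^1(\mathbf T;\mathbb F_p)$ over the composition factors $\mathbb F_p$ of $G$. Part (b) and Hölder's inequality show that $\mathbf EX^2$ is bounded. Hence
$$0\le\mathbf E(X-X')\le(\mathbf EX^2)^{1/2}\,\mathbf P(X\ne X')^{1/2}\to0 .$$
This proves $\mathbf EX\to1$. The limit law follows from Wood's theorem. $\Box$

## 6 Appendix

### 6.1 Concentration against matrices of low rank

Proof of Lemma 3.2: Each admissible $B$ has the form $\sum_{i\le r}\lambda_iv_iv_i^*$, with $|\lambda_i|\le1$ and unit vectors $v_i$. Discretizing these parameters gives a set of at most $e^{Cn}$ admissible matrices that is $s/4$-dense in the Frobenius norm. Since $\|A_\chi-\mathbf EA_\chi\|_F\le2$, it suffices to bound the probability that the trace exceeds $s/2$ for some member $B$ of this set.

For fixed $B$, the trace is a sum of independent centered variables indexed by the pairs $x<y$. The variable for $x,y$ lies in an interval of length $4|B(x,y)|/n$, and the squares of these lengths sum to at most $8/n^2$. Hoeffding's inequality gives the bound $\exp(-s^2n^2/16)$. $\Box$

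### 6.2 Counting small cores

Aronshtam, Linial, Łuczak and Meshulam [ALLM] proved a similar estimate for minimal cores, and the separation of vertices by degree follows their argument. We need a sum over all cores, so we give a proof.

Proof of Lemma 3.3: Call a core *connected* if its triangles are connected through shared edges. The components of a core are cores. Let $b_k$ count the connected cores with $k$ triangles and no tetrahedron boundary. The sum in the lemma is at most
$$\exp\Big(\sum_{k\le\zeta n^2}b_k(a/n)^k\Big)-1,$$
so it suffices to show that the inner sum tends to $0$.

In a core, the link of each vertex has minimum degree at least two. Each vertex therefore lies in at least three triangles, and there are at most $k$ vertices. If there are exactly $k$, every link is a $3$-cycle, which forces a tetrahedron boundary. Thus $b_k=O(n^{k-1})$ for each fixed $k$.

For general $k\le n^2$, put $\omega=(k/n^2)^{1/4}$. In this proof, call a vertex *heavy* if it lies on more than $\omega n$ edges of the core, and *light* otherwise. There are at most $3k/2$ edges, so the number $h$ of heavy vertices satisfies
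$$h\le3\omega\sqrt k\le\min(3\sqrt k,\,3\omega n).$$

We encode a connected core as follows. First give the heavy set, in at most $(n+1)^{3\sqrt k}$ ways. Next give the $k_2$ triangles having at least two heavy vertices, in at most
$$(h^2n)^{k_2}/k_2!\le e^k(9\omega n)^{k_2}$$
ways. Then give a starting triangle, in at most $n^3$ ways.

Explore from the starting triangle, processing edges in the order in which they are found. At each edge, reveal the triangles containing it that have not yet been found. Those with at least two heavy vertices are already specified. For the others, we record how many there are at each edge, in at most $6^k$ ways altogether, and then give the third vertex of each.

Call such a step *cheap* if the third vertex is heavy or is already known to be adjacent to a light end of the current edge. A cheap step has at most $5\omega n$ options, and any other step has at most $n$. There are at most $2^k$ choices for which steps are cheap.

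For $i=0,1$, let $k_i$ be the number of triangles with exactly $i$ heavy vertices, and let $u_i$ of these be found in steps that are not cheap. Such a step reveals $2-i$ new edges with both ends light. Every edge lies in at least two triangles, so
$$2u_0+u_1\le(3k_0+k_1)/2 .$$
Adding the inequality $u_1\le k_1$ gives $u_0+u_1\le3k/4$. Thus at least $k/4-1$ triangles carry a factor $\omega$ in the encoding. Since $\omega^{-1}\le\sqrt n$, we obtain, with an absolute constant $C$,
$$b_k(a/n)^k\le\Big(Ca\,(n+1)^{7/\sqrt k}\,(k/n^2)^{1/16}\Big)^k .$$

For $224^2\le k\le n$, the expression in parentheses is $O(n^{-1/32})$. For $n\le k\le\zeta n^2$, it is at most $1/2$ when $\zeta$ is small and $n$ is large. These two ranges contribute $o(1)$. The finitely many smaller values of $k$ contribute $O(1/n)$. $\Box$
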